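\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\oM}{\overline{\mathcal{M}}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title{Dubrovin's superpotential and the large genus limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a one-instanton formula, with exponentially small error, for the large genus behaviour of topological recursion on any spectral curve with simple regular ramification, compact or not. It applies to every semi-simple conformal Frobenius manifold, and shows that the large genus limit recovers Dubrovin's superpotential. We deduce the exact asymptotics of the free energies when a node of the curve is the nearest obstruction. As an application we find the asymptotic number of plane curves of degree $d$ and genus $g$, uniformly for $g\to\infty$ and $g\le\theta_0d$.
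\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Goal of the paper}
Dunin-Barkowski, Norbury, Orantin, Popolitov and Shadrin \cite{DNOPS} proved, under compactness and compatibility assumptions, that Dubrovin's superpotential is a spectral curve for the cohomological field theory (CohFT) of a semi-simple Frobenius manifold. They wanted an actual curve, instead of formal series, in order to bring analysis to bear on the CohFT. Xiong and Zhou \cite{XZ} have since constructed a connected non-compact spectral curve at every semi-simple point.

Existence is therefore settled. However, each fixed genus depends only on a finite jet of the curve, so these results do not yet say what the curve knows beyond its jets. The basic question of this kind is how the invariants behave as $g\to\infty$. Physicists predict that the answer is an instanton integral over the spectral curve \cite{MSW,EGGLS}. The goal of this paper is to prove that prediction without assuming that the curve is compact or algebraic, and to use it in enumerative geometry.

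\subsection{Description of the main results}
Let $\sigma$ be the local involution at a ramification point. Two objects govern the answer. They are the \emph{action} and the \emph{wave function}
\[
S(z)=\int_z^{\sigma z}y\,dx,\qquad
\Psi(z)=\frac1{E(z,\sigma z)}\exp\sum_{\substack{n\ge1\\ 2g-2+n>0}}\frac{\hbar^{2g-2+n}}{n!}\int_{\sigma z}^z\!\!\cdots\!\int_{\sigma z}^z\omega_{g,n},
\]
where $E$ is the prime form of $\omega_{0,2}$. Write $\Psi=\sum\hbar^j\Psi_j$. Suppose that the curve has no singularity in the region $|S|<L$ around the ramification points, in the sense of Section~\ref{sec:TR}. Our main result, Theorem~\ref{thm:main}, gives for $\chi=2g-2$
\begin{equation}\label{eq:intro}
F_g=\frac1{2\pi}\sum_{j<\chi/2}\Gamma(\chi-j)\Res\frac{\Psi_j}{S^{\chi-j}}+O\left(\frac{\chi!}{(cL)^{\chi}}\right),
\end{equation}
with an absolute constant $c>1$. Here $\Res$ is the sum of the residues at the ramification points. The theorem also covers all correlators with a fixed number of insertions. It has three consequences.

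First, for every semi-simple conformal Frobenius manifold and every $z$ near a ramification point,
\[
\omega_{g,1}(z)\sim\pi^{-1}\,\Gamma(2g-1)\,S(z)^{1-2g}\,\Psi_0(z)
\]
(Theorem~\ref{thm:corr}). Thus the large genus limit of the CohFT returns the period $\int p\,d\lambda$ of Dubrovin's superpotential.

Second, suppose that the region $|S|<L$ stops at a single pair $\pm z_*$ of simple zeros of $dS$. Then
\[
F_g\sim\frac{\kappa}{\pi^{3/2}}\,\frac{\Gamma(2g-5/2)}{S(z_*)^{2g-2}},
\]
with an explicit constant $\kappa\neq0$ (Theorem~\ref{thm:free}).

Third, let $N_{g,d}$ be the number of irreducible plane curves of degree $d$ and genus $g$ through $3d-1+g$ general points. Theorem~\ref{thm:plane} determines $N_{g,d}$ up to a factor $1+O(1/g)$, uniformly for $g\le\theta_0d$. The exponential rate is the Legendre transform of the logarithm of a period of the superpotential of $\mathbb{CP}^2$.

We do not prove endless continuation of the Borel transform. The asymptotics of $F_g$ is obtained only when the nearest obstruction is a zero of $dS$, and the constant $\theta_0>0$ is not explicit.

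\subsection{Contributions to large genus asymptotics}

\subsubsection{General spectral curves}
Borot, Eynard and Giacchetto \cite{BEG} proved upper bounds of order $(2g)!$ for arbitrary curves. They left open the optimal exponential rate. Exact asymptotics have been proved for particular curves:
\begin{itemize}
\item the Airy curve, by Aggarwal \cite{Agg}, with refinements in \cite{EGGGL,GYZ};
\item the Painlev\'e I curve, by Kapaev \cite{Kap};
\item the Weil--Petersson curve, by Mirzakhani and Zograf \cite{MZ}, with the constant found by Liu and Xu \cite{LX}.
\end{itemize}
Formula \eqref{eq:intro} needs no differential equation in $x$ and no positivity. This matters for targets such as $\mathbb{CP}^2$, whose superpotential is transcendental.

\subsubsection{Plane curves}
The asymptotics of $N_{g,d}$ for fixed $g$ was conjectured by Di Francesco and Itzykson \cite{DI}. It was studied in low genus in \cite{Zin}, and Guo, Tian and Xu \cite{GTX} recently obtained complete expansions for every fixed genus. The singular point that controls it was examined by Guzzetti \cite{Guz}. We pass from fixed genus to genus proportional to the degree.

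\subsubsection{The method}
The idea that a ramification point is dressed by the integral of $e^{-S/\hbar}\Psi$ is due to Kostov and Orantin \cite{KO}. The use of determinantal formulas together with the large order behaviour of the Airy series comes from \cite{EGGGL}, where the number of marked points is fixed. A general curve requires Airy correlators with arbitrarily many points. We prove an identity whose error is exponentially small for up to about $g/\log g$ points, and we show by Aggarwal's bound that all longer correlators together are exponentially negligible.

\subsection{Guide to the paper}
Section~\ref{sec:facts} collects the known results that we use. Section~\ref{sec:main} proves the main theorem, up to two statements on the Airy curve that are established in Section~\ref{sec:airy}. Sections~\ref{sec:corr}, \ref{sec:free} and~\ref{sec:plane} treat the correlation differentials, the free energies and plane curves.

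\section{Recollection of basic facts}\label{sec:facts}

\subsection{Spectral curve topological recursion}\label{sec:TR}
Our spectral curve is a disjoint union of simply connected domains $U_1,\dots,U_N\subset\C$. Each contains $0$ and is invariant under $\sigma z=-z$. On $U_i$ we have $x=u_i-z^2/2$ and a holomorphic function $y$ with $y'(0)\ne0$. The symmetric bidifferential $B$ on $U_i\times U_j$ is $\delta_{ij}\,dz\,dz'/(z-z')^2+B^{\rm reg}$, with $B^{\rm reg}$ holomorphic. Any global curve with simple regular ramification restricts to such data. The action
\[
S(z)=\int_z^{-z}y\,dx=\tfrac23y'(0)z^3+\cdots
\]
is odd. Starting from $\omega_{0,2}=B$, the recursion \cite{EO} is
\[
\omega_{g,n+1}(z_0,z_I)=\Res_{z}\frac{\int_z^{-z}B(\cdot,z_0)}{2\,dS(z)}\Big(\omega_{g-1,n+2}(z,-z,z_I)+\sum{}'\,\omega(z,z_{I_1})\,\omega(-z,z_{I_2})\Big).
\]
The sum runs over the splittings of $g$ and $I$ that do not involve $\omega_{0,1}$.

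A \emph{test function} is a collection of odd holomorphic germs at the $N$ origins. Put
\[
\langle f_1,\dots,f_n\rangle_g=\Res_{z_1}\cdots\Res_{z_n}f_1(z_1)\cdots f_n(z_n)\,\omega_{g,n},\qquad F_g=\frac{\langle S\rangle_g}{4g-4}\quad(g\geq2).
\]
Replacing $S$ by $S/A$ multiplies $F_g$ by $A^{2g-2}$. The generating series of all these numbers is
\[
F(\varphi)=\sum_{2g-2+n>0}\frac{\hbar^{2g-2+n}}{n!}\langle\varphi,\dots,\varphi\rangle_g,
\]
where the terms with $n=0$ are $\hbar^{2g-2}F_g$.

The value of $\omega_{g,n}$ at a point $z$ is obtained by inserting the test function $f_z(z')=\frac12\int_{-z'}^{z'}B(\cdot,z)$. Its integral from $-z$ to $z$ is obtained by inserting
\[
\varphi_z(z')=\delta_{ij}\log\frac{z-z'}{z+z'}+\frac12\int_{-z'}^{z'}\int_{-z}^zB^{\rm reg},\qquad z\in U_i,\ z'\in U_j .
\]
Define
\begin{gather}
P(z)=\frac{dz}{2z}\exp\Big(\frac12\int_{-z}^z\int_{-z}^zB^{\rm reg}\Big),\notag\\
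\Psi(z;\varphi)=P(z)\,e^{2\varphi(z)+F(\varphi+\varphi_z)-F(\varphi)}=\sum_{j\geq0}\hbar^j\Psi_j(z;\varphi).\label{eq:Psi}
\end{gather}
The form $P=1/E(z,-z)$ is given by the same expression in any odd coordinate. We write $\Psi_j(z)=\Psi_j(z;0)$. These 1-forms are holomorphic on $U_i\setminus0$, and they satisfy $\Psi_0=P$ and $\sigma^*\Psi_j=(-1)^j\Psi_j$.

Let $D_i(L)$ be the component of $\{|S|<L\}\subset U_i$ containing $0$, and let $D(L)=\bigsqcup D_i(L)$. A \emph{node} is a zero of $dS$ other than the origins. We call $L$ \emph{admissible} if each $D_i(L)$ is relatively compact in $U_i$ and contains no node. All small $L$ are admissible. For admissible $L$, the map $S$ is proper on $D_i(L)$ and ramified only at $0$. Hence the equation
\[
S=\tfrac23w^3
\]
defines an odd coordinate $w$ that identifies $D_i(L)$ with a round disc.

\subsection{Frobenius manifolds}\label{sec:FM}
Consider a point of a conformal Frobenius manifold at which the operator $\U$ of multiplication by the Euler field $E$ has distinct eigenvalues $u_i$. We work in an orthonormal eigenbasis of $\U$, and denote the components of the unit $\un$ by $h_i\neq0$. The matrix $R(\zeta)=1+R_1\zeta+\cdots$ is determined recursively by $\U$ and the grading operator $\mu$, starting from $[R_1,\U]=\pm\mu$ (the sign depends on conventions) \cite{Dub,Giv}. The recursion gives $\|R_k\|\le C^{k+1}k!$, locally uniformly. Therefore the series
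\begin{equation}\label{eq:curve}
y|_{U_i}=\sum_k\big([\zeta^k]R^{-1}\un\big)^i\frac{z^{2k+1}}{(2k+1)!!},\qquad
B^{\rm reg}=\sum_{k,l}V^{ij}_{kl}\frac{z^{2k}z'^{2l}\,dz\,dz'}{(2k-1)!!\,(2l-1)!!}
\end{equation}
converge near the origins. Here $\sum V_{kl}\zeta^k\zeta'^l=(1-R^{-1}(\zeta)R^{-1}(\zeta')^T)/(\zeta+\zeta')$. These series depend holomorphically on $\U$, and this remains true where some $h_i$ vanishes.

By \cite{DOSS} and \cite{Giv,Tel}, the recursion for \eqref{eq:curve} computes the homogeneous CohFT at this point. The $F_g$ are its primary potentials, and the ancestor correlators are the numbers $\langle f_1,\dots,f_n\rangle_g$ for suitable test functions. By \cite[Theorem~3.1]{DNOPS}, if $(\lambda,p)$ is Dubrovin's superpotential, then $x=\lambda$ and $y$ is the odd part of $p$. So $S=\int_z^{\sigma z}p\,d\lambda$.

\subsection{Topological recursion via the Airy curve}
Take variables $p_{i,k}$ with $1\le i\le N$ and $k\geq1$ odd. We give $p_{i,k}$ \emph{degree} $k$ and \emph{length} $1$. Let $\E$ be the linear functional on polynomials in these variables whose only non-zero cumulants are
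\[
\E^{\rm conn}\,[p_{i,k_1}\cdots p_{i,k_n}]=\hbar^{\chi}\prod_ak_a!!\int_{\oM_{g,n}}\prod_a\psi_a^{(k_a-1)/2},\qquad \chi=2g-2+n=\tfrac13\sum_a k_a .
\]
Only monomials of degree $3\chi$ contribute to the coefficient of $\hbar^\chi$, so $\E$ extends to formal series. We identify the test function $w^k$ on $U_i$ with $p_{i,k}$. We use three known facts.

\emph{The graph sum} \cite{Ey,DOSS}. Expand in the coordinates $w$
\[
b(w,w')=\frac14\int_{-w}^w\int_{-w'}^{w'}\Big(B-\frac{\delta_{ij}\,dw_1dw_2}{(w_1-w_2)^2}\Big)=\sum b_{ik,jl}\,w^kw'^l,
\]
and put $b(p,p)=\sum b_{ik,jl}\,p_{i,k}p_{j,l}$. The sum over graphs with Airy vertices and edges $b$ reads
\begin{equation}\label{eq:graph}
e^{F(\varphi)}=\E\exp\big(\tfrac12b(p,p)+\varphi\big).
\end{equation}

\emph{Aggarwal's bound} \cite[Proposition~1.2]{Agg}:
\begin{equation}\label{eq:agg}
\prod_a(2d_a+1)!!\int_{\oM_{g,n}}\prod_a\psi_a^{d_a}\le\Big(\frac32\Big)^{n-1}\frac{(6g-5+2n)!!}{24^g\,g!}.
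\end{equation}

\emph{The determinantal formula} \cite{BE}, see also \cite{EGGGL,ABDKS}. For $\nu=\frac13,\frac23$ put
\[
a^\nu_k=\frac{\cos\pi\nu}{\pi}\,\frac{\Gamma(k+\frac12-\nu)\Gamma(k+\frac12+\nu)}{k!},
\]
so that $a_0^\nu=1$ and $|a_k^\nu|\le k!$. With $S(s)=\frac23s^3$, define
\[
\alpha(s)=\sum_k a_k^{1/3}\Big(\frac{-\hbar}{S(s)}\Big)^k,\qquad
\beta(s)=s\sum_k a_k^{2/3}\Big(\frac{-\hbar}{S(s)}\Big)^k,
\]
\[
K(s,t)=\frac{\beta(s)\alpha(-t)-\alpha(s)\beta(-t)}{s^2-t^2}.
\]
The kernel $K$ has a simple pole at $s=t$ with residue $1$, and it is regular at $s=-t$. We regard $s,t$ as points in a union of $N$ copies of $\C^*$. Both $K(s,t)$ and $1/(s-t)$ are set to zero for points in different copies. For $s,t$ in the $i$-th copy let $\ell_{s,t}=\sum_kp_{i,k}(t^{-k}-s^{-k})/k$. If $s_a$ and $t_a$ lie in the same copy for each $a$, then
\begin{equation}\label{eq:det}
\det\big(K(s_a,t_b)\big)_{a,b=1}^n=\det\Big(\frac1{s_a-t_b}\Big)_{a,b=1}^n\;\E\exp\sum_a\ell_{s_a,t_a}.
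\end{equation}

\section{The one-instanton formula}\label{sec:main}

For a series $H=\sum H_j\hbar^j$ and a number $A\neq0$, put
\[
I_\chi(A,H)=\frac1{2\pi}\sum_{0\le j<\chi/2}\Gamma(\chi-j)\,A^{j-\chi}H_j .
\]

\begin{theorem}\label{thm:main}
There is an absolute constant $c>1$ with the following property. Let $L$ be admissible, and let $\varphi$ be odd and holomorphic on $D(L)$. Then
\begin{equation}\label{eq:main}
[\hbar^\chi]F(\varphi)=\Res_zI_\chi\big(S(z),\Psi(z;\varphi)\big)+O\big(\chi!\,(cL)^{-\chi}\big).
\end{equation}
Moreover, for every $\rho<L$,
\begin{equation}\label{eq:gevrey}
[\hbar^\chi]F(\varphi)=O(\chi!\,\rho^{-\chi}),\qquad[\hbar^\chi]e^{\pm F(\varphi)}=O(\chi!\,\rho^{-\chi}).
\end{equation}
The implied constants depend only on $N$, $L$, $\rho$, and on bounds for $b$ and $\varphi$ on a compact subset of $D(L)$.
\end{theorem}

Setting $\varphi=0$ gives \eqref{eq:intro}. Since the error is uniform in $\varphi$, Cauchy's estimates allow us to differentiate \eqref{eq:main} in $\varphi$. This gives the corresponding formula for every $\langle f_1,\dots,f_n\rangle_g$ with $n$ fixed.

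For $w$ in the $i$-th copy, let $p+2[w]$ denote the shift $p_{i,k}\mapsto p_{i,k}+2w^k$, and let $\ell_w=\ell_{w,-w}$. Define
\[
\E_w\Phi=\E\big[\Phi(p+2[w])\,e^{\ell_w}\big],\qquad
\mathcal I_\chi\Phi=\Res_wI_\chi\big(S(w),\E_w\Phi\big)\frac{dw}{2w}.
\]
By homogeneity, $\mathcal I_\chi$ vanishes on monomials of degree other than $3\chi$. The proof rests on two estimates, which we prove in Section~\ref{sec:airy}.

\begin{lemma}\label{lem:moment}
For a monomial $\Phi$ of length $n$ and degree $3\chi$,
\[
0\le[\hbar^\chi]\E\Phi\le48^n\,n^{n/3}\,(3/2)^\chi\chi!\,.
\]
\end{lemma}

\begin{proposition}\label{prop:mono}
There is an absolute constant $C_0$ such that, for a monomial $\Phi$ of length $n$ and degree $3\chi\ge6$,
\[
\big|[\hbar^\chi]\E\Phi-\mathcal I_\chi\Phi\big|\le N\chi^{C_0n}\,(3/4)^\chi\chi!\,.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\rho=\frac23r^3<L$. Put $\Phi=\exp(\frac12b(p,p)+\varphi)$ and $Z=\E\Phi=e^{F(\varphi)}$. As a test function, $\ell_w$ is $\log\frac{w-w'}{w+w'}$. Thus $\varphi_z=\ell_w+2b(\cdot,w)$ and $P=e^{2b(w,w)}dw/2w$, where $w=w(z)$. Then \eqref{eq:graph} and \eqref{eq:Psi} give
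\begin{equation}\label{eq:H}
H:=\E_w\Phi\,\frac{dw}{2w}=Z\cdot\Psi(z;\varphi).
\end{equation}

\emph{Step 1: upper bounds.} For a series in the $p_{i,k}$, let $\|\cdot\|_r$ be the sum of the absolute values of its coefficients, weighted by $r^{\deg}$. This norm is submultiplicative, and it is finite on $b(p,p)$ and $\varphi$. So the part $\Phi_n$ of length $n$ satisfies
\begin{equation}\label{eq:gauss}
\|\Phi_n\|_r\le[t^n]\exp\big(\tfrac12\|b\|_rt^2+\|\varphi\|_rt\big)\le M^{n+1}n^{-n/2}
\end{equation}
for some $M$. Lemma~\ref{lem:moment} gives
\begin{equation}\label{eq:b1}
\big|[\hbar^j]\E\Phi_n\big|\le48^nn^{n/3}\|\Phi_n\|_r\,j!\,\rho^{-j}.
\end{equation}

Let $|w|=r$ and $r'=(3/4)^{1/3}r$. The series $\Phi_n(p+2[w])$ has length at most $n$ and norm at most $3^n\|\Phi_n\|_r$. The norm $\|\ell_w\|_{r'}$ is an absolute constant. Apply Lemma~\ref{lem:moment} at radius $r'$ to $\Phi_n(p+2[w])\ell_w^m/m!$. Summing over $m$, and using $(n+m)^{n+m}\le2^{n+m}n^nm^m$, we get
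\begin{equation}\label{eq:b2}
\big|[\hbar^j]\E_w\Phi_n\big|\le C^{n+1}n^{n/3}\|\Phi_n\|_r\,j!\,(3\rho/4)^{-j}.
\end{equation}
Since $\binom\chi j\ge2^j$ for $j\le\chi/2$, integration over the circles $|w|=r$ yields
\begin{equation}\label{eq:b3}
|\mathcal I_\chi\Phi_n|\le NC^{n+1}n^{n/3}\|\Phi_n\|_r\,\chi!\,\rho^{-\chi}.
\end{equation}
By \eqref{eq:gauss}, all these bounds are summable over $n$. In particular $Z_j=O(j!\rho^{-j})$, and $H_j=O(j!(3\rho/4)^{-j})$ on $|w|=r$.

\emph{Step 2: the partition function.} Define $n_0$ by $\chi^{C_0n_0}=(3/2)^\chi$. Thus $n_0=\epsilon\chi/\log\chi$ with $\epsilon>0$ absolute. For $n\le n_0$, Proposition~\ref{prop:mono} gives
\[
\big|[\hbar^\chi]\E\Phi_n-\mathcal I_\chi\Phi_n\big|\le N(3/4)^\chi\|\Phi_n\|_r\,\chi!\,\rho^{-\chi}.
\]
For $n>n_0$ we bound the two terms separately, by \eqref{eq:b1} and \eqref{eq:b3}. Their total is at most a constant times $\chi!\rho^{-\chi}$ times
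\[
\sum_{n>n_0}(CM)^nn^{-n/6}=O(e^{-\epsilon\chi/7}).
\]
Hence, with an absolute $c_1>1$,
\begin{equation}\label{eq:Z}
Z_\chi=\Res I_\chi(S,H)+O\big(\chi!\,(c_1\rho)^{-\chi}\big).
\end{equation}

\emph{Step 3: the logarithm.} Let $Y=(1-\sum_{k\ge1}|Z_k|\hbar^k)^{-1}$. The sum of $\prod k_i!$ over the compositions of $k$ into $m$ positive parts is at most $4^m(k-m+1)!$, which is at most $4^mk!/(m-1)!$ (compare \cite{Ben}). Therefore $Y_k=O(k!\rho^{-k})$. The series $Y$ majorizes $Z^{\pm1}$ and $\log Z$, which proves \eqref{eq:gevrey}.

Expand $\log Z=\sum_m(-1)^{m-1}(Z-1)^m/m$ and take the coefficient of $\hbar^\chi$. The terms containing a factor $Z_k$ with $k>\chi/2$ add up to
\[
\sum_{j<\chi/2}(Z^{-1})_jZ_{\chi-j}.
\]
In every other term, some initial group of factors has total order $k\in[\chi/4,3\chi/4]$. In this range $\binom\chi k\ge2^{\chi/2}$. So these terms contribute at most
\[
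\sum_{\chi/4\le k\le3\chi/4}Y_kY_{\chi-k}=O(\chi\,2^{-\chi/2}\chi!\,\rho^{-\chi}).
\]

Now substitute \eqref{eq:Z} for $Z_{\chi-j}$. The errors add up to $O(\chi\,c_1^{-\chi/2}\chi!\rho^{-\chi})$. The main terms are
\[
\frac1{2\pi}\Res\,\Gamma(\chi-j-l)\,S^{j+l-\chi}(Z^{-1})_jH_l,\qquad j<\frac\chi2,\quad l<\frac{\chi-j}2.
\]
By \eqref{eq:H}, those with $j+l<\chi/2$ sum to $\Res I_\chi(S,\Psi)$. The others have $\chi/2\le j+l<3\chi/4$ and $l<\chi/2$. Each of them is
\[
O\big(2^{-\chi/2}(4/3)^{\chi/2}\chi!\,\rho^{-\chi}\big).
\]
This proves \eqref{eq:main} with error $O(\chi!(c_2\rho)^{-\chi})$, for an absolute $c_2>1$. Take $c=\sqrt{c_2}$ and $\rho=L/c$.
\end{proof}

\section{Airy correlators with many points}\label{sec:airy}

\begin{proof}[Proof of Lemma~\ref{lem:moment}]
We first bound a cumulant. Since $6g-5+2n<2(\chi+g)$, we have $(6g-5+2n)!!\le2^{\chi+g}(\chi+g)!$. Also $\binom{\chi+g}{g}\le3^g(3/2)^\chi$. So \eqref{eq:agg} bounds a cumulant of length $n$ and degree $3\chi$ by $3^n(3/2)^\chi\chi!$. The cumulant vanishes unless $\chi\ge m(n):=\max(1,n-2)$.

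The moment is a sum over set partitions. It remains to bound $\sum\prod_J\chi_J!$ by $16^nn^{n/3}\chi!$. Here $J$ runs over the blocks of a partition, $\chi_J\ge m(|J|)$ and $\sum\chi_J=\chi$. By log-convexity of the factorial, the product is at most its value when all $\chi_J$ but one take their minimal values.

Let the other blocks have sizes $n_1,\dots,n_q$. Put $n'=\sum n_a$ and $m=\sum m(n_a)\le\chi$. There are at most $2^n$ such ordered lists of sizes. Each contributes at most
\[
\binom n{n'}\frac{n'!}{q!\prod n_a!}\,(\chi-m)!\prod m(n_a)!\;\le\;2^n\chi!\,\frac{n'!}{q!\,m!}.
\]
We have $q\le m\le n'\le m+2q$, and so $2n'/3\le q+m\le2n$. Therefore
\[
\frac{n'!}{q!\,m!}\le4^n\frac{n'!}{(q+m)!}\le4^nn^{n/3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mono}]
Let $\Phi=\prod_{a=1}^np_{i_a,k_a}$, and note that $n\le3\chi$. We write $\approx$ for equality up to $N\chi^{O(n)}(3/4)^\chi\chi!$, with an absolute constant in the exponent.

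\emph{Step 1: contours.} Put $\delta=1/(5n\chi)$. Let $s_a$ run over the circle $|s_a|=1+4a\delta$ in the copy $i_a$, and let $t_a$ run over $|t_a-s_a|=\delta$. All these points have modulus in $(1,1+1/\chi]$, and $|s_a^2-t_b^2|\ge\delta$. Define
\[
\mathcal C(G)=\oint\!\cdots\!\oint G\,\prod_a\frac{s_a^{k_a}ds_a}{2\pi\ii}\,\frac{dt_a}{2\pi\ii\,(t_a-s_a)}.
\]
Then $|\mathcal C(G)|\le e^6\max|G|$. We claim that
\begin{equation}\label{eq:extract}
\mathcal C\Big(\det\Big(\frac1{s_a-t_b}\Big)\exp\sum_a\ell_{s_a,t_a}\Big)=\Phi .
\end{equation}
The $t$-integrals take the constant terms at $t_a=s_a$. By Cauchy's determinant formula, the result is a sum over partial matchings of $\{1,\dots,n\}$. A matched pair contributes $(s_a-s_b)^{-2}$, and an unmatched index contributes $\sum_kp_{i_a,k}s_a^{-k-1}$. A matched pair integrates to zero over the inner of its two circles. This proves \eqref{eq:extract}. The identity stays valid after the shift $p\mapsto p+2[w]$ with $|w|=1$.

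Let $\Delta=\det(K(s_a,t_b))$. By \eqref{eq:det} and \eqref{eq:extract}, $\mathcal C(\Delta)=\E\Phi$. Let $\Delta^+(w)$ be the determinant of size $n+1$ obtained by adding the pair $(s_0,t_0)=(w,-w)$. Adding this pair multiplies the Cauchy determinant by
\[
\frac1{2w}\prod_a\frac{(s_a-w)(t_a+w)}{(s_a+w)(t_a-w)},
\]
where the product is over the indices in the same copy as $w$. This product is exactly the factor by which the shift $p\mapsto p+2[w]$ multiplies $\exp\sum\ell_{s_a,t_a}$. Hence $\mathcal C(\Delta^+(w))=\E_w\Phi/2w$ for $|w|=1$. It therefore suffices to prove, uniformly on our contours, that
\begin{equation}\label{eq:goal}
[\hbar^\chi]\Delta\approx\oint_{|w|=1}I_\chi\big(S(w),\Delta^+(w)\big)\frac{dw}{2\pi\ii}.
\end{equation}
The integral is summed over the $N$ copies.

\emph{Step 2: the Airy series.} Let $W_\nu(t)=\sqrt{t/\pi}\,e^{t/2}K_\nu(t/2)$, where $K_\nu$ is the Bessel function. Its asymptotic series is $\sum(-1)^la^\nu_lt^{-l}$. For $t>0$, the remainder after $m\geq1$ terms is bounded by the first omitted term \cite[\S10.40(ii)]{DLMF}. The Mellin transform of $e^{-t}K_\nu(t)$ gives
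\[
a^\nu_k=\frac{\cos\pi\nu}\pi\int_0^\infty t^{k-1}e^{-t}W_\nu(t)\,dt,\qquad k\ge1 .
\]
Insert the truncated series, and use $\cos\pi\nu=\pm\frac12$. For both $\gamma=\alpha$ and $\gamma=\beta$, for $1\le|s|\le2$ and $1\le m<k$, we obtain
\begin{equation}\label{eq:dingle}
\gamma_k(s)=\frac1{2\pi}\sum_{l<m}\Gamma(k-l)\,S(-s)^{l-k}\gamma_l(-s)+O\big(m!\,\Gamma(k-m)(3/2)^k\big).
\end{equation}
We also have $|\gamma_k(s)|\le2\,k!(3/2)^k$.

\emph{Step 3: the determinant.} The determinant $\Delta$ is a sum of at most $2^nn!$ terms. Each term is a rational function, bounded by $\delta^{-n}$ and even in every variable, times a product of $2n$ series. There is one series $\gamma(s_a)$ for each $a$, and one series $\gamma(-t_b)$ for each $b$. The coefficient of $\hbar^\chi$ in the product is a sum over at most $(\chi+1)^{2n}$ ways to distribute $\chi$ among the factors.

Suppose that no factor has order greater than $\chi/2$. Then the product of the factorials is at most $\Gamma(\chi/2+1)^2=O(\chi\,2^{-\chi}\chi!)$. So these distributions contribute $\approx0$.

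Otherwise exactly one factor has order $k=\chi-j$ with $j<\chi/2$. Apply \eqref{eq:dingle} to it, with $m=\lceil\chi/2\rceil-j$. The error is again $\approx0$, because
\[
j!\,m!\,\Gamma(k-m)\le\lceil\chi/2\rceil!\,\lfloor\chi/2\rfloor!\,.
\]
The main terms are those of total order $j+l<\chi/2$, and in them one variable has changed sign. We conclude that
\begin{equation}\label{eq:flip}
[\hbar^\chi]\Delta\approx\sum_aI_\chi\big(S(-s_a),\Delta|_{s_a\to-s_a}\big)+\sum_bI_\chi\big(S(t_b),\Delta|_{t_b\to-t_b}\big).
\end{equation}

\emph{Step 4: residues.} For $1\le|w|\le2$, the only poles of $\Delta^+(w)$ come from the entries $K(w,t_b)$ and $K(s_a,-w)$. Expanding along the added row or column gives
\[
\Res_{w=t_b}\Delta^+dw=-\Delta|_{t_b\to-t_b},\qquad\Res_{w=-s_a}\Delta^+dw=-\Delta|_{s_a\to-s_a}.
\]
So the right-hand side of \eqref{eq:flip} equals the integral in \eqref{eq:goal} minus the same integral over $|w|=2$.

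On $|w|=2$ we have $[\hbar^j]\Delta^+=O(\chi^{O(n)}j!(3/2)^j)$ for $j<\chi/2$. Here the entry $K(w,-w)$ is bounded by its values $K(w,t)$ on $|t+w|=\frac12$. Since $|S(w)|=8\cdot\frac23$ and $\chi-j>\chi/2$, this integral gains a factor $8^{-\chi/2}$. It is therefore $\approx0$, which proves \eqref{eq:goal}.
\end{proof}

\section{Superpotential from the correlation differentials}\label{sec:corr}

We first record a bound on the wave function. Let $L$ be admissible, and let $z$ range over a compact subset of $\bigsqcup U_i$ disjoint from $D(L)$. Then $\varphi_z$ is holomorphic on $D(L)$, with locally uniform bounds. By \eqref{eq:Psi} and \eqref{eq:gevrey},
\begin{equation}\label{eq:psibound}
\Psi_j(z)=O\big(j!\,(3L/4)^{-j}\big).
\end{equation}
We will also use the following estimate, valid for fixed $J$:
\begin{equation}\label{eq:tail}
\sum_{J\le j<\chi/2}\Gamma(\chi-j)\,j!\,(4/3)^j=O\big(\Gamma(\chi-J)\big).
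\end{equation}
It holds because the summand is log-convex in $j$ and exponentially small at $j\approx\chi/2$.

\begin{theorem}\label{thm:corr}
Let $L$ be admissible and let $z\in D(L)$ with $S(z)\neq0$. For every $J$, as $g\to\infty$,
\[
\omega_{g,1}(z)=\frac1\pi\sum_{j<J}\frac{\Gamma(2g-1-j)}{S(z)^{2g-1-j}}\,\Psi_j(z)+O\Big(\frac{\Gamma(2g-1-J)}{|S(z)|^{2g}}\Big).
\]
\end{theorem}

\begin{proof}
Let $\chi=2g-1$ and $L_1=|S(z)|$. Apply Theorem~\ref{thm:main} with the admissible value $L_1$ and with $\varphi=tf_z$, and differentiate at $t=0$. Up to $O(\chi!(cL_1)^{-\chi})$,
\[
\omega_{g,1}(z)=\Res_{z'}I_\chi\Big(S(z'),\,\Psi(z')\big(2f_z(z')+G(z')\big)\Big),
\]
where $G(z')=\partial_t|_{t=0}\big(F(\varphi_{z'}+tf_z)-F(tf_z)\big)$. The coefficients of $G$ are holomorphic on $D(L)$ away from the origins.

Move the contour to $|S(z')|=L_2$, where $L_1<L_2<L$. By \eqref{eq:gevrey}, the coefficients of $\Psi$ and $\Psi G$ are $O(j!(3L_1/4)^{-j})$ on this contour. So the new integral is
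\[
O\big(\chi!\,L_1^{-\chi}(L_1/L_2)^{\chi/2}\big).
\]
We have crossed the poles $z'=\pm z$ of $2f_z(z')$, each with residue $-dz$. By parity they contribute equally, and their total is $2I_\chi(S(z),\Psi(z))$. Now apply \eqref{eq:psibound} and \eqref{eq:tail}.
\end{proof}

The form $\Psi_0=P$ has no zeros, which gives the following converse to \cite[Theorem~3.1]{DNOPS}.

\begin{corollary}
At any point of a conformal Frobenius manifold with distinct canonical coordinates, and for all $z\neq0$ near a ramification point,
\[
\lim_{g\to\infty}\frac{(2g)^2\,\omega_{g,1}(z)}{\omega_{g+1,1}(z)}=\Big(\int_z^{\sigma z}p\,d\lambda\Big)^2 .
\]
Here the right-hand side is understood as in Section~\ref{sec:FM}.
\end{corollary}

\section{Nodes and the free energies}\label{sec:free}

\begin{theorem}\label{thm:free}
Let $L$ be admissible. Suppose that the nodes on the boundary of $D(L)$ are simple zeros of $dS$, and denote them by $\pm z_1,\dots,\pm z_m$. Put
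\[
A_a=S(z_a),\qquad\kappa_a=\lim_{D(L)\ni z\to z_a}\Big(1-\frac{S(z)}{A_a}\Big)^{1/2}\,\frac{S\,P}{dS}(z).
\]
Then $\kappa_a^2=-A_a\,(P/dz)(z_a)^2/(2S''(z_a))\neq0$, and
\[
F_g=\frac{\Gamma(2g-5/2)}{\pi^{3/2}}\Big(\sum_{a=1}^m\frac{\kappa_a}{A_a^{2g-2}}+O\big(g^{-1}L^{-2g}\big)\Big).
\]
The estimate is locally uniform in holomorphic families of such curves in which $L$, $m$ and the $A_a$ are constant.
\end{theorem}

\begin{proof}
Near a simple node, the set $\{|S|<L\}$ consists of two sectors. Only one of them lies in $D(L)$. Otherwise a loop on which $|S|\le L$ would enclose points with $|S|>L$, contradicting the maximum principle. So the limit $\kappa_a$ is well defined. The formula for $\kappa_a^2$ follows from $S-A_a\sim\frac12S''(z_a)(z-z_a)^2$.

The inverse map $z(w)$ extends continuously to the closed disc. It is holomorphic across the boundary, except at the points $\pm w_a$ corresponding to the nodes. Near $w_a$ it is a holomorphic function of $(1-w/w_a)^{1/2}$. Therefore $\Psi_j=k_j(w)\,dw/w$, where $k_j$ continues to a larger punctured disc slit radially at the points $\pm w_a$. Near $w_a$, the function $k_j$ is $(1-w/w_a)^{-1/2}$ times a holomorphic function of $(1-w/w_a)^{1/2}$. In particular
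\[
k_0(w)\sim\sqrt3\,\kappa_a(1-w/w_a)^{-1/2}.
\]

Let $\chi=2g-2$. We have $\Res S^{j-\chi}\Psi_j=(3/2)^{\chi-j}[w^{3(\chi-j)}]k_j$, summed over the discs. Singularity analysis \cite[Chapter~VI]{FS} gives
\[
\Res S^{-\chi}\Psi_0=\frac2{\sqrt{\pi\chi}}\sum_a\kappa_aA_a^{-\chi}+O(\chi^{-3/2}L^{-\chi}),\qquad
\Res S^{1-\chi}\Psi_1=O(\chi^{-1/2}L^{-\chi}).
\]
The factor $2$ appears because $z_a$ and $-z_a$ contribute equally.

For the terms $j\ge2$ of \eqref{eq:intro}, integrate over the boundary of $D(L)$. By \eqref{eq:psibound} and \eqref{eq:tail}, their total is $O(\Gamma(\chi-2)L^{-\chi})$. The theorem now follows from $\Gamma(\chi)/\sqrt\chi=\Gamma(\chi-\frac12)(1+O(1/\chi))$. All the bounds used depend only on the data on fixed compact sets, which gives the uniformity.
\end{proof}

Keeping more terms in the singularity analysis gives a complete expansion in powers of $1/g$.

\begin{example}
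Take $y=\sin(2\pi z)/2\pi$ on $U_1=\C$, with $B^{\rm reg}=0$. Then $F_g=\int_{\oM_g}e^{2\pi^2\kappa_1}$ is the Weil--Petersson volume, where $\kappa_1$ denotes the Mumford class. The nearest nodes are $\pm\frac12$, with $A=1/4\pi^2$ and $\kappa=1/(2\sqrt2\,\pi)$. The theorem gives
\[
F_g\sim\frac{(2g-3)!\,(4\pi^2)^{2g-3}}{\sqrt{\pi g}},
\]
in agreement with \cite{MZ,LX}.
\end{example}

In a Frobenius manifold, the hypothesis of Theorem~\ref{thm:free} holds near a generic point of the locus where a component of the unit vanishes.

\begin{corollary}\label{cor:fold}
Let the data $(y,B)$ on fixed discs depend holomorphically on a parameter $\varepsilon$ near $0$. Suppose that on $U_1$ the odd part of $y$ is $h(\varepsilon)z+k(\varepsilon)z^3+\cdots$, where $h$ has a simple zero at $\varepsilon=0$ and $k(0)\ne0$. Suppose also that $y'(0)\neq0$ on the other discs at $\varepsilon=0$. Then for small $\varepsilon\ne0$ there is exactly one pair of nodes $\pm z_*$ close to the origin of $U_1$. With $A=S(z_*)$,
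\[
F_g=\pi^{-3/2}\,\kappa(\varepsilon)\,\Gamma(2g-5/2)\,A^{2-2g}\big(1+O(1/g)\big),
\]
uniformly in $\varepsilon$. The functions $A^2/\varepsilon^5$ and $\kappa$ are holomorphic and non-zero at $\varepsilon=0$, and $\kappa(0)=1/\sqrt{120}$.
\end{corollary}

\begin{proof}
The square $z_*^2$ is holomorphic in $\varepsilon$, with $z_*^2\sim-h/k$ and $A\sim\frac4{15}hz_*^3$. Both $A^2$ and $\kappa^2$ are even in $z_*$, so they are meromorphic in $\varepsilon$.

Replace $S$ by $S/A$. Rescale $z=z_*\zeta$ on $U_1$, and $z=A^{1/3}\zeta$ on the other discs. The rescaled data are holomorphic in $\varepsilon^{1/6}$ on any fixed disc in $\zeta$. At $\varepsilon=0$ they become
\[
B^{\rm reg}=0,\qquad S|_{U_1}=\tfrac12(5\zeta^3-3\zeta^5),\qquad S|_{U_i}={\rm const}\cdot\zeta^3\quad(i>1).
\]
For all small $\varepsilon$, the only nodes in a large fixed disc are $\zeta=\pm1$ in $U_1$, and $S=\pm1$ there. So $L=1$ is admissible.

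At $\varepsilon=0$ the segment $[0,1]$ is mapped monotonically onto $[0,1]$. For small $\varepsilon$, the lift of $[0,1]$ therefore ends near $\zeta=1$. It must end at $\zeta=1$, since this double root is the only nearby solution of $S=1$. Hence the nodes lie on the boundary of $D(1)$, and Theorem~\ref{thm:free} applies uniformly. In the limit $P=d\zeta/2\zeta$ and $S''(1)=-15$, which gives $\kappa(0)=1/\sqrt{120}$.
\end{proof}

\section{Plane curves of high genus}\label{sec:plane}

Let $\partial_0=\un,\partial_1,\partial_2$ be the standard flat basis for the quantum cohomology of $\mathbb{CP}^2$. The metric is $\eta(\partial_a,\partial_b)=\delta_{a+b,2}$, and $\mu={\rm diag}(-1,0,1)$. By homogeneity it is enough to consider the points $(t_0,t_1,t_2)=(0,X,1)$. There the potentials are
\[
G(X)=\sum_{d\geq1}\frac{N_{0,d}\,e^{dX}}{(3d-1)!},\qquad F_g(X)=\sum_{d\geq1}\frac{N_{g,d}\,e^{dX}}{(3d-1+g)!}\quad(g\ge2).
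\]
The series $G$ converges for ${\rm Re}\,X\ll0$, and the WDVV equation reads \cite{DI}
\begin{equation}\label{eq:wdvv}
\Theta\,G'''=Q,\qquad\Theta=27+2G'-3G'',\qquad Q=6G-33G'+54G''+G''^2 .
\end{equation}
Let $X_0$ be the abscissa of convergence of $G$, and put $\varepsilon=\sqrt{X_0-X}$. The next proposition is needed for the statement, and is proved after the theorem.

\begin{proposition}\label{prop:P2}
The number $X_0$ is finite. The operator $\U(X)$ is continuous on ${\rm Re}\,X\le X_0$, and has distinct eigenvalues there. All $h_i$ are non-zero on this half-plane, except at $X\in X_0+2\pi\ii\mathbb Z$. Near $X_0$, the spectral curve \eqref{eq:curve} is holomorphic in $\varepsilon$ and satisfies the hypotheses of Corollary~\ref{cor:fold}.
\end{proposition}

Thus we obtain the function $\kappa(X)$ and the period
\[
A(X)=\int_{z_*}^{\sigma z_*}p\,d\lambda=(X_0-X)^{5/4}a(\varepsilon),
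\]
where $a$ is holomorphic and $a(0)\ne0$. For real $X<X_0$ close to $X_0$, the numbers $F_g(X)$ are positive. So $A^2>0$ by Corollary~\ref{cor:fold}, and we choose the sign so that $A>0$.

\begin{theorem}\label{thm:plane}
There is $\theta_0>0$ such that the following holds for $2\le g\le\theta_0d$. The equation
\[
-(2g-2)\,A'(X)/A(X)=d
\]
has a unique real solution $X_*<X_0$ close to $X_0$. As $g\to\infty$, uniformly in $d\geq g/\theta_0$,
\[
\frac{N_{g,d}}{(3d-1+g)!}=\frac{\kappa(X_*)\,\Gamma(2g-5/2)}{2\pi^2\sqrt{(1-g)\,(\log A)''(X_*)}}\;\frac{e^{-dX_*}}{A(X_*)^{2g-2}}\,\big(1+O(1/g)\big).
\]
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:P2}, the free energy of the curve \eqref{eq:curve} is holomorphic on ${\rm Re}\,X<X_0$. It equals $F_g(X)$ for ${\rm Re}\,X\ll0$ by \cite{Giv}. So the series $F_g(X)$ converges on the whole half-plane, and
\begin{equation}\label{eq:cauchy}
\frac{N_{g,d}}{(3d-1+g)!}=\frac1{2\pi}\int_{-\pi}^\pi F_g(X_*+\ii Y)\,e^{-d(X_*+\ii Y)}\,dY .
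\end{equation}
We have $-A'/A=\frac54(X_0-X)^{-1}(1+O(\varepsilon))$, and this function is monotone near $X_0$. So $X_*$ exists and is unique, and $\delta=X_0-X_*$ is of order $g/d$.

Write $Y=\delta t$. Then
\[
\log\frac{|A(X_*+\ii Y)|}{A(X_*)}=\frac58\log(1+t^2)+\log\frac{|a(\sqrt{\delta-\ii Y})|}{a(\sqrt\delta)} .
\]
The last term is even in $t$. It is $O(\sqrt\delta\,t^2)$ for $|t|\le1$, and it is $O(\sqrt{|Y|})$ for $|t|\geq1$. Hence, for a small fixed $Y_0$ and all small $\delta$,
\[
|A(X_*+\ii Y)|\ge A(X_*)(1+t^2)^{1/2},\qquad|Y|\le Y_0 .
\]
On this range we insert Corollary~\ref{cor:fold} into \eqref{eq:cauchy}. In the variable $t$, the phase divided by $2g-2$ is analytic near $0$, uniformly in $\delta$, and it has a uniformly non-degenerate critical point at $t=0$. Laplace's method gives the stated main term, with relative error $O(1/g)$.

It remains to treat $Y_0\le|Y|\le\pi$. The set $\{X_0-1\le{\rm Re}\,X\le X_0,\ Y_0\le|{\rm Im}\,X|\le\pi\}$ is compact, and on it the eigenvalues are distinct and all $h_i\ne0$. So \eqref{eq:gevrey} gives $|F_g|\le C^g(2g)!$ on this set. The main term is at least
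\[
e^{-dX_*}\,\delta\,(2g)!\,C^{-g}\delta^{-5(g-1)/2}.
\]
For small $\theta_0$, the remaining part of \eqref{eq:cauchy} is therefore exponentially smaller than the main term.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:P2}]
\emph{The singular point.} The first paragraph of the argument is classical, see \cite{DI,Zin}. The series $Q$, $G'''$ and $3G''-2G'$ have positive coefficients. So \eqref{eq:wdvv} gives $3G''-2G'<27$ for real $X<X_0$. Hence $X_0<\infty$, and $G,G',G''$ converge absolutely on ${\rm Re}\,X\le X_0$. By the triangle inequality, $\Theta\ne0$ on this half-plane outside $X_0+2\pi\ii\mathbb Z$. With $v=G''$ as independent variable, \eqref{eq:wdvv} becomes
\[
\frac{dX}{dv}=\frac\Theta Q,\qquad\frac{dG}{dv}=\frac{G'\Theta}Q,\qquad\frac{dG'}{dv}=\frac{v\,\Theta}Q .
\]
This system is analytic at the point corresponding to $X_0$, because $Q>0$ there. If $\Theta(X_0)\ne0$, then $G$ would be analytic at $X_0$, contradicting Pringsheim's theorem. So $\Theta\sim-3(v-v_0)$ and $X_0-X\sim\frac3{2Q}(v-v_0)^2$. Thus $G,G',G''$ are holomorphic in $\varepsilon$, and $\Theta$ has a simple zero at $\varepsilon=0$.

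\emph{The eigenvalues.} At our points $E=3\partial_1-\partial_2$. In the flat basis,
\[
\U=\begin{pmatrix}0&\beta&\gamma\\3&v&\beta\\-1&3&0\end{pmatrix},\qquad\beta=6G''-2G',\quad\gamma=27G''-27G'+6G .
\]
So $\U$ is continuous on the closed half-plane and holomorphic in $\varepsilon$. We have $E^2=\U E=(3\beta-\gamma,\,3v-\beta,\,9)$. It follows that
\[
\det(\un,E,E^2)=\Theta,\qquad\Theta\,\partial_1\equiv9E+E^2\pmod\un .
\]

Let $\Lambda=\prod_{i<j}(u_i-u_j)^2$. It is non-zero for ${\rm Re}\,X\ll0$. In canonical coordinates $E^k=\sum u_i^k\partial_{u_i}$. So the derivatives of $\log\Lambda$ along $\un$, $E$ and $E^2$ are $0$, $6$ and $4\,{\rm tr}\,\U=4v$ respectively. Therefore
\[
\frac{d\log\Lambda}{dX}=\frac{54+4G''}{\Theta}.
\]
The right-hand side is integrable up to every point of the closed half-plane, including $X_0$. Hence $\Lambda$ never vanishes there.

Computing the same determinant in the orthonormal eigenbasis gives
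\[
\Theta^2=\pm\Lambda\,(h_1h_2h_3)^2.
\]
So the $h_i$ are non-zero wherever $\Theta\ne0$. At $\varepsilon=0$ exactly one of them, say $h_1$, vanishes, and its zero is simple.

\emph{The cubic coefficient.} At $X_0$ we have $\beta=27+3v$. So $\xi=3\partial_0+\partial_1$ is an eigenvector of $\U$, with $\eta(\xi,\xi)=1$ and $\eta(\xi,\un)=0$. It is therefore the eigenvector that belongs to $u_1$. By \eqref{eq:curve}, it remains to show that $\eta(\xi,R_1\un)\ne0$.

Since $\un\perp\xi$, we can choose $e$ with $(\U-u_1)e=\un$. Using $\mu\xi=-3\cdot\un$ and the skew-symmetry of $\mu$, we find
\[
\eta(\xi,R_1\un)=\eta(\xi,[R_1,\U]e)=\pm\eta(\xi,\mu e)=\pm3\,\eta(\un,e).
\]
Suppose that $\eta(\un,e)=0$. Then $e$ lies in the span of $\un$ and $\xi$. So $(\U-u_1)e$ is a multiple of $E-u_1\un$, and it cannot equal $\un$. This contradiction completes the proof.
\end{proof}

\begin{remark}
If $g\to\infty$ and $g=o(d^{1/3})$, then $a(\sqrt\delta)^{2g}\sim a(0)^{2g}$, and Theorem~\ref{thm:plane} reduces to
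\[
\frac{N_{g,d}}{(3d-1+g)!}\sim\frac{\Gamma(2g-5/2)\,a(0)^{2-2g}}{\sqrt{120}\,\pi^{3/2}\,\Gamma\big(\frac52(g-1)\big)}\;d^{(5g-7)/2}\,e^{-dX_0}.
\]
This exhibits the exponent of Di Francesco and Itzykson. When $g$ is proportional to $d$, the whole function $A(X)$ enters.
\end{remark}

\end{document}
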